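\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\lin}{\lambda_{\mathrm{in}}}
\newcommand{\lout}{\lambda_{\mathrm{out}}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Convex billiards with infinite entropy]{Smooth strictly convex billiards with infinite topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the billiard map of a strictly convex $C^\infty$ table can have infinite topological entropy. This requires a point where the curvature vanishes to infinite order, and it is generic among tables with such a point. We also find the optimal bound on how fast entropy can accumulate near the grazing directions.
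\end{abstract}
\maketitle

\section{Introduction}
By a \emph{table} we mean a counterclockwise $C^\infty$ embedding $\gamma:\R/\Z\to\R^2$ with curvature $\kappa\ge0$. It bounds a convex domain $\Omega$, and it is \emph{strictly convex} if it contains no segment. In that case the billiard map $T$ is a homeomorphism of the compact annulus $X=\partial\Omega\times[0,\pi]$, where the second coordinate $\theta$ is the angle between the tangent and the outgoing chord. So $T$ has a well defined topological entropy $\htop(T)\in[0,\infty]$.

When $\kappa>0$ the map $T$ is smooth up to the boundary of $X$. The general theory of smooth maps, in particular the theorem of Newhouse \cite{New}, then gives the following.
\begin{thm}
\label{thm:known}
If $\kappa>0$ everywhere, then $\htop(T)<\infty$, and $\mu\mapsto h_\mu(T)$ is upper semicontinuous on the space of $T$-invariant probability measures.
\end{thm}
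If $\kappa$ has a zero, then $T$ is still smooth in the interior of $X$, but the dynamics near the boundary changes. Mather \cite{MatG} showed that there are then orbits coming arbitrarily close to both boundary circles. The entropy of the Liouville measure remains finite, by the work of Katok and Strelcyn \cite[Part V]{KS}. To our knowledge it has remained open whether the topological entropy must be finite as well.

Infinite entropy does occur for dispersing billiards with infinite horizon, as Chernov showed \cite{Che}. For convex tables, the entropy is generically positive \cite{BDLGT}, and for stadia it is less than $\log 3.5$ \cite{CT}. The closest result we know is due to Clarke and Ram\'irez-Ros \cite{CR}. For $C^1$ tables made of circular arcs they obtain infinite entropy for a return map near the boundary of $X$, and they point out that this statement does not concern the billiard map itself.

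We show that the entropy can be infinite, and we identify the degeneracy responsible. Call a point of a table \emph{flat} if $\kappa$ and all its derivatives vanish there. Let $\F$ be the space of tables for which $\gamma(0)$ is flat, with the $C^\infty$ topology. It is a Baire space, being closed in an open subset of $C^\infty(\R/\Z,\R^2)$.
\begin{thm}
\label{thm:dichotomy}
\leavevmode
\begin{enumerate}
\item Every table without flat points has $\htop(T)<\infty$.
\item Every table in a residual subset of $\F$ has positive curvature away from $\gamma(0)$ and satisfies $\htop(T)=\infty$.
\end{enumerate}
\end{thm}
In particular, the billiard maps in (ii) are not topologically conjugate to any Lipschitz map of the closed annulus. The two parts together give the following characterization.
\begin{cor}
\label{cor:closure}
A table is a $C^\infty$ limit of strictly convex tables of infinite topological entropy if and only if it has a flat point.
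\end{cor}
Large entropy can only come from orbits that nearly graze. For $0<\beta<1$ consider the compact invariant set
$$X_\beta=\{z\in X:\ \beta\le\theta(T^nz)\le\pi-\beta\text{ for all }n\in\Z\}.$$
\begin{thm}
\label{thm:upper}
Every strictly convex table satisfies $\htop(T|X_\beta)=o(\log(1/\beta))$ as $\beta\to0$.
\end{thm}
No smaller rate holds for all tables. This is the content of the next theorem, from which part (ii) of Theorem~\ref{thm:dichotomy} follows.
\begin{thm}
\label{thm:measure}
Let $\omega:(0,1)\to[0,\infty)$ satisfy $\omega(\beta)=o(\log(1/\beta))$ as $\beta\to0$. Every table in a residual subset of $\F$ has positive curvature away from $\gamma(0)$ and admits numbers $\beta_k\to0$ and ergodic probability measures $\mu_k$ on $X_{\beta_k}$ such that
$$h_{\mu_k}(T)>\omega(\beta_k)\quad\text{and}\quad\mu_k\to\delta_{(\gamma(0),0)}\text{ in the weak$^*$ topology.}$$
\end{thm}
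Thus the entropies can tend to infinity while all the mass escapes from the open annulus, and both conclusions of Theorem~\ref{thm:known} fail.

Near the flat point we will make the table look like a chain of thin half-ellipses, each replaced by an inscribed polygon with slightly rounded corners. An orbit can cross the $n$th of them by way of any one of $M_n$ corners. The angles decay like $4^{-n}$, which leaves room for $M_n$ to grow exponentially at no cost in a prescribed $C^r$ norm. We then join these excursions to one another using a bounded number of collisions.

Kadyrov \cite{Kad} counted concatenations of long excursions, joined in bounded time, to obtain positive entropy with full escape of mass on the space of lattices. Our entropy count has the same form. The joining is done here by Birkhoff's method of maximizing the perimeter \cite{Bir}, with constraints as in Mather's work on twist maps \cite{MatV}. The rounded corners play the role of the anti-integrable limit of Aubry and Abramovici \cite{AA}; see also \cite{BT}.

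In \S\ref{sec:prelim} we collect standard facts and deduce Theorem~\ref{thm:dichotomy}(ii) and Corollary~\ref{cor:closure}. In \S\ref{sec:upper} we prove the upper bounds. In \S\ref{sec:setup} we reduce Theorem~\ref{thm:measure} to Theorem~\ref{thm:main}, which is proved in \S\ref{sec:construction}.

\section{Preliminaries}
\label{sec:prelim}
\subsection{Entropy}
Let $T$ be a homeomorphism of a compact metric space $(Y,d)$, and put $d_n(z,z')=\max_{0\le i<n}d(T^iz,T^iz')$. A set is \emph{$(n,\epsilon)$-separated} if its points are at mutual $d_n$-distance at least $\epsilon$. The topological entropy is the limit, as $\epsilon\to0$, of the upper exponential growth rate of the largest cardinality of such a set. We use two classical results.
\begin{thm}[Variational principle, {\cite[Chapter 8]{Wal}}]
\label{thm:var}
The topological entropy of $T$ is the supremum of $h_\mu(T)$ over the ergodic invariant probability measures $\mu$.
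\end{thm}
\begin{thm}[Katok, {\cite[Theorem 1.1]{Kat}}]
\label{thm:katok}
Let $\mu$ be ergodic, and let $N_\mu(n,\epsilon)$ be the least number of $d_n$-balls of radius $\epsilon$ whose union has measure at least $1/2$. Then
$$h_\mu(T)=\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\log N_\mu(n,\epsilon).$$
\end{thm}

\subsection{The billiard map}
We write $L$ for the perimeter of the table and $s$ for arc length, and we give $X$ the flat metric $d$ of the coordinates $(s,\theta)$. For a strictly convex table, $T$ is the identity on $\partial X$ and a smooth diffeomorphism of the interior.

Let $z=(s,\theta)$ be an interior point, let $Tz=(s_1,\theta_1)$, and let $\ell=\ell(z)$ be the length of the chord from $s$ to $s_1$. The total curvature of the counterclockwise arc from $s$ to $s_1$ is $\theta+\theta_1$. The differential of $T$ is given by the usual formulas (see \cite[Part V]{KS})
\begin{equation}
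\label{eqn:DT}
ds_1=\frac{(\kappa(s)\ell-\sin\theta)\,ds+\ell\,d\theta}{\sin\theta_1},\qquad
d\theta_1=\kappa(s_1)\,ds_1-\kappa(s)\,ds-d\theta.
\end{equation}

For any table and $u,v,w\in\R/\Z$ we put $|uv|=|\gamma(u)-\gamma(v)|$ and
$$G(u,v,w)=|uv|+|vw|-|uw|.$$
This is the length gained by inserting $v$ between $u$ and $w$. If $u\ne v$ and $v\ne w$, let $\theta^-(u,v)$ and $\theta^+(v,w)$ be the angles in $[0,\pi]$ that $\gamma'(v)$ makes with $\gamma(v)-\gamma(u)$ and with $\gamma(w)-\gamma(v)$, respectively. Then
\begin{equation}
\label{eqn:variation}
\frac{\partial}{\partial v}\big(|uv|+|vw|\big)=|\gamma'(v)|\big(\cos\theta^-(u,v)-\cos\theta^+(v,w)\big).
\end{equation}
This derivative has the sign of $\theta^+-\theta^-$, and its vanishing is the law of reflection.

\subsection{Tables with a segment}
A flat point can be opened up into a segment.
\begin{lem}
\label{lem:segment}
Every $\gamma\in\F$ is the $C^\infty$ limit, as $\tau\to0$, of tables $\gamma_\tau$ whose curvature vanishes exactly on $[-\tau,\tau]$.
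\end{lem}
\begin{proof}
Write $\gamma'=|\gamma'|(\cos\phi,\sin\phi)$. Then $\phi'\ge0$ has integral $2\pi$ and vanishes to infinite order at $0$. Fix a smooth $\chi:\R\to[0,1]$ that vanishes exactly on $[-1,1]$ and equals $1$ outside $[-2,2]$. Define $\phi_\tau$ by $\phi_\tau(0)=\phi(0)$ and
$$\phi_\tau'(t)=c_\tau\,\chi(t/\tau)\big(\phi'(t)+e^{-1/\tau}\big),\qquad |t|\le1/2,$$
where $c_\tau$ makes the integral $2\pi$. The derivatives of $\chi(t/\tau)$ grow only polynomially in $1/\tau$, so flatness gives $\phi_\tau\to\phi$ in $C^\infty$.

Put $e_\tau=(\cos\phi_\tau,\sin\phi_\tau)$ and consider the linear equation
$$\int_0^1|\gamma'|\big(1+\langle\zeta,e_\tau\rangle\big)e_\tau\,dt=0$$
for $\zeta\in\R^2$. Its matrix converges to a positive definite one and its constant term tends to $0$. So it has a solution $\zeta_\tau\to0$. The curve with $\gamma_\tau(0)=\gamma(0)$ and $\gamma_\tau'=|\gamma'|(1+\langle\zeta_\tau,e_\tau\rangle)e_\tau$ is closed and converges to $\gamma$. For small $\tau$ it is embedded, and its curvature is a positive multiple of $\phi_\tau'$.
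\end{proof}

\subsection{Some deductions}
\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(ii), assuming Theorem~\ref{thm:measure}]
Take $\omega(\beta)=\sqrt{\log(1/\beta)}$. Then $\htop(T)\ge h_{\mu_k}(T)\to\infty$.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{cor:closure}, assuming Theorem~\ref{thm:dichotomy}]
A table with a flat point belongs to $\F$ after a shift of the parameter, and residual subsets of $\F$ are dense. Conversely, let $\gamma$ be a limit of tables of infinite entropy. By part (i) each of them is flat at some parameter $t_k$. Then $\gamma$ is flat at any accumulation point of $(t_k)$.
\end{proof}

\section{The proof of Theorem \ref{thm:dichotomy}(i) and Theorem \ref{thm:upper}}
\label{sec:upper}
Fix a strictly convex table and regard $\kappa$ as an $L$-periodic function of arc length. Constants in this section may depend on the table. For an interval $I$ with $0<|I|\le2L$, put $\kappa(I)=\int_I\kappa\,ds$ and $\kappa_I=\max_I\kappa$. We measure the concentration of the curvature by
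$$R(\beta)=\sup\Big\{\frac{|I|\,\kappa_I}{\kappa(I)}:\ \kappa(I)\ge\beta\Big\}\ge1.$$
\begin{lem}
\label{lem:R}
For every integer $r\ge1$ we have $R(\beta)=O_r(\beta^{-1/r})$. If there is no flat point, then $R$ is bounded.
\end{lem}
\begin{proof}
Taylor's formula and the equivalence of norms on polynomials of degree less than $r$ give
$$\kappa_{I'}\le C_r\big(\kappa(I')/|I'|+|I'|^r\big)$$
for every interval $I'$. Given $I$, choose $I'\subset I$ of length $\min\{|I|,(\kappa_I/2C_r)^{1/r}\}$ with $\kappa_{I'}=\kappa_I$. Then $\kappa(I)\ge\kappa(I')\ge\kappa_I|I'|/2C_r$, and therefore
\begin{equation}
\label{eqn:ratio}
\frac{|I|\,\kappa_I}{\kappa(I)}\le C_r'\big(1+|I|\,\kappa_I^{-1/r}\big).
\end{equation}
If $\kappa(I)\ge\beta$ then $\kappa_I\ge\beta/2L$, which proves the first claim.

If there is no flat point, compactness gives $r$ and $c>0$ such that $\max_{0\le j<r}|\kappa^{(j)}|\ge c$ everywhere. The same two tools give $\kappa_I\ge c'|I|^{r-1}-C|I|^r$ for $|I|\le1$. Hence $\kappa_I\ge c''|I|^r$ for all short $I$. After decreasing $c''$ this holds whenever $|I|\le 2L$, because $\kappa_I$ increases with $I$. So \eqref{eqn:ratio} is bounded.
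\end{proof}
On the interior of $X$ we measure tangent vectors by the norm
$$\|(ds,d\theta)\|_z=\frac{|ds|}{\ell(z)}+\frac{|d\theta|}{\sin\theta}.$$
\begin{lem}
\label{lem:derivative}
There is $C\ge1$ such that $\|D_zT\|\le CR(\beta)^4$ whenever $\beta\le\theta(Tz)\le\pi-\beta$.
\end{lem}
\begin{proof}
Write $T^jz=(s_j,\theta_j)$, $\ell_1=\ell(Tz)$ and $R=R(\beta)$. By continuity there is $\theta_*>0$ such that $\theta\le\theta_*$ implies $\theta,\theta_1,\theta_2\le1/4$. On the compact set $\theta_*\le\theta\le\pi-\theta_*$ the norm of $DT$ is bounded. Reversing the orientation if necessary, we may therefore assume $\theta\le\theta_*$.

Let $I=[s,s_1]$ and $I_1=[s_1,s_2]$. Both $\kappa(I)=\theta+\theta_1$ and $\kappa(I_1)=\theta_1+\theta_2$ are at least $\beta$. Let $\psi$ be the angle from the first chord to the tangent. Along $I$ it increases from $-\theta$ to $\theta_1$, with $\psi'\le\kappa_I$ and $\int_I\sin\psi\,ds=0$. Comparing the positive and negative parts of this integral, we get
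$$\frac{\theta_1^2}{3\kappa_I}\le\frac{1-\cos\theta_1}{\kappa_I}\le\theta|I|.$$
So $\theta_1^2\le3R\,\theta(\theta+\theta_1)$, which implies $\theta_1\le6R\theta$. The argument is symmetric in the two ends of $I$, and it applies to $I_1$ as well. Hence
\begin{equation}
\label{eqn:angles}
\theta\le6R\theta_1,\qquad\theta_2\le6R\theta_1,\qquad\kappa_I\ell\le R(\theta+\theta_1)\le7R^2\theta_1.
\end{equation}
Next, $\kappa(I\cup I_1)\le14R\theta_1$, so that
$$\frac{\theta_1}{|I_1|}\le\kappa_{I\cup I_1}\le\frac{14R^2\theta_1}{|I|}.$$
We have $|I_1|\le2\ell_1$ because $\theta_1,\theta_2\le1/4$. Thus $\ell\le28R^2\ell_1$.

Now let $|ds|\le\ell$ and $|d\theta|\le\sin\theta$. By \eqref{eqn:DT} and \eqref{eqn:angles},
$$|ds_1|\le\frac{\ell(\kappa_I\ell+2\theta)}{\sin\theta_1}\le38R^2\ell=O(R^4\ell_1),$$
and $|d\theta_1|\le38R^2\kappa_I\ell+\kappa_I\ell+\theta=O(R^4\sin\theta_1)$.
\end{proof}
Let $\hat d$ be the length metric of our norm. On the interior of $X$ it is locally bi-Lipschitz equivalent to $d$. Moreover $d\le C_0\hat d$ for a constant $C_0$, since $\ell$ and $\sin\theta$ are bounded.
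\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(i)]
By the two lemmas, $T$ is $A$-Lipschitz for $\hat d$, for some $A\ge1$. Let $\mu$ be ergodic. If $\mu(\partial X)=1$, its entropy is zero. Otherwise $\mu(\partial X)=0$, and the interior contains a compact set $Y$ with $\mu(Y)>1/2$.

We can cover $Y$ by $O_{Y,\epsilon}(A^{2n})$ subsets of $\hat d$-diameter less than $\epsilon A^{-n}$. Each of them lies in a $d_n$-ball of radius $C_0\epsilon$. Theorem~\ref{thm:katok} gives $h_\mu(T)\le2\log A$, and Theorem~\ref{thm:var} gives $\htop(T)\le2\log A$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
On a neighborhood of $X_\beta$ we have $\|DT\|\le A:=CR(\beta/2)^4$. So $\hat d(Tz,Tz')\le A\,\hat d(z,z')$ for all sufficiently close $z,z'\in X_\beta$. The preceding argument, with $Y=X_\beta$ and small $\epsilon$, gives
$$\htop(T|X_\beta)\le2\log A\le\frac8r\log\frac1\beta+O_r(1)$$
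for every $r$.
\end{proof}

\section{Initial setup and concatenation lemma}
\label{sec:setup}
In this section we describe an open condition on the table that forces many orbits to exist. A \emph{circuit} consists of the following data:
\begin{itemize}
\item numbers $-1/2<a<b<1/2$, numbers $\nu>0$ and $0<\beta<1$, and an integer $m\ge1$;
\item nonempty finite families $\PP_1,\dots,\PP_p$, with $p\ge3$, of nondegenerate closed intervals in $(a,b)$, called \emph{windows}. All windows are pairwise disjoint, and those of $\PP_i$ lie to the left of those of $\PP_{i+1}$.
\end{itemize}
We write $Q_i$ for the union of the windows in $\PP_i$, and $J$ for the arc $[b,a+1]$ of $\R/\Z$. We also put
$$K=\prod_{i=1}^p\#\PP_i,\qquad p(\epsilon)=\#\{i<p:\ Q_i\cup Q_{i+1}\subset[-\epsilon,\epsilon]\}.$$

Given a table, call a triple $(u,v,w)$ with $v\in Q_i$ \emph{admissible} if both of the following hold:
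\begin{itemize}
\item $u\in Q_{i-1}$ when $i>1$, while $u\in J\cup Q_p$ and $G(u,a,v)\le\nu$ when $i=1$;
\item $w\in Q_{i+1}$ when $i<p$, while $w\in J\cup Q_1$ and $G(v,b,w)\le\nu$ when $i=p$.
\end{itemize}
We say that the table \emph{carries} the circuit if it satisfies three conditions.
\begin{itemize}
\item[(C1)] Every admissible triple has $\theta^-(u,v)+\theta^+(v,w)>2\beta$. It has $\theta^-(u,v)<\theta^+(v,w)$ if $v$ is the left endpoint of a window, and $\theta^-(u,v)>\theta^+(v,w)$ if $v$ is the right endpoint of a window.
\item[(C2)] If $u\in J\cup Q_p$, $w\in Q_1$ and $G(u,a,w)\ge\nu$, then $\theta^-(u,a)>\theta^+(a,w)$. If $u\in Q_p$, $w\in J\cup Q_1$ and $G(u,b,w)\ge\nu$, then $\theta^-(u,b)<\theta^+(b,w)$.
\item[(C3)] $L<m\nu$ and $L\beta^2<\nu$.
\end{itemize}
Strict convexity is not required in this definition.
\begin{lem}
\label{lem:open}
The tables carrying a given circuit form an open set.
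\end{lem}
\begin{proof}
This is clear for (C3). Suppose that $\gamma_k\to\gamma$ and that each $\gamma_k$ violates (C1) or (C2). Along a subsequence the same inequality is violated, and the offending triples converge. The hypotheses on the triple are closed conditions, so the limit triple satisfies them for $\gamma$. Its middle point differs from the other two; in (C2) this is because $G\ge\nu>0$. So the angles converge, and $\gamma$ violates the same strict inequality.
\end{proof}
The next lemma joins arbitrary passages through the windows into a single orbit. We charge a price $\nu$ for each collision in $J$, and let the variational problem decide how many such collisions to use.
\begin{lem}[Concatenation lemma]
\label{lem:concat}
Suppose that a strictly convex table carries a circuit. Let $q\ge1$, and choose windows $P_{k,i}\in\PP_i$ for $1\le k\le q$ and $1\le i\le p$. Then $X_\beta$ contains a periodic orbit that closes up after $q$ rounds, where the $k$th round consists of one collision in each of $P_{k,1},\dots,P_{k,p}$, in this order, followed by at most $m$ collisions in $J$.
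\end{lem}
\begin{proof}
Consider the closed inscribed polygons with $q$ rounds, the $k$th of which has vertices $v_{k,i}\in P_{k,i}$ followed by $m_k\ge0$ \emph{free} vertices
$$b\le y_{k,1}\le\dots\le y_{k,m_k}\le a+1.$$
The numbers $m_k$ are allowed to vary. All these polygons have length at most $qL$. Hence the quantity
$$\text{length}-\nu(m_1+\dots+m_q)$$
attains its maximum. Fix a maximizer.

Deleting a free vertex $y$ with neighbors $u,w$ cannot increase this quantity, so
\begin{equation}
\label{eqn:gain}
G(u,y,w)\ge\nu.
\end{equation}
In particular consecutive vertices are distinct. Deleting all free vertices of one round loses length at most $L$. So $m_k\nu\le L$, and $m_k\le m$ by (C3).

Inserting a free vertex at $a$ just before $v_{k,1}$, or at $b$ just after $v_{k,p}$, cannot increase the quantity either. Therefore each $v_{k,i}$ forms an admissible triple with its two neighbors. If $v_{k,i}$ were an endpoint of its window, then by (C1) and \eqref{eqn:variation} we could increase the length by moving it into the window.

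A free vertex at $a+1$ would be the last one of its round. By \eqref{eqn:gain}, (C2) and \eqref{eqn:variation}, moving it slightly into $J$ would increase the length. A free vertex at $b$ is excluded in the same way.

So every vertex can be moved in both directions, and $\theta^-=\theta^+$ at each of them. The polygon is thus a billiard orbit. Let $\theta$ be its angle at a vertex $v$ with neighbors $u,w$. Since $p\ge3$, these three points are distinct and in counterclockwise order, so $2\theta<\pi$. If $v$ lies in a window, then $\theta>\beta$ by (C1). If $v$ is free, projection to the tangent at $v$ gives $|uw|\ge(|uv|+|vw|)\cos\theta$. Then
$$\nu\le G(u,v,w)\le L(1-\cos\theta)\le L\theta^2,$$
and $\theta>\beta$ by (C3).
\end{proof}
\begin{cor}
\label{cor:entropy}
If a strictly convex table carries a circuit, then there is a compact invariant set $\Lambda\subset X_\beta$ with
$$\htop(T|\Lambda)\ge\frac{\log K}{p+m}.$$
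For $0<\epsilon<1/2$, every invariant probability measure on $\Lambda$ gives mass at least $p(\epsilon)/(p+m)$ to the set
$$W_\epsilon=\Big\{(\gamma(v),\theta):\ |v|\le\epsilon,\ \ \theta\le\int_{\gamma([-\epsilon,\epsilon])}\kappa\,ds\Big\}.$$
\end{cor}
\begin{proof}
Let $\Lambda$ be the set of points of $X_\beta$ whose two-sided itinerary is a concatenation of blocks $Q_1\cdots Q_pJ^j$ with $0\le j\le m$. It is compact and invariant.

Lemma~\ref{lem:concat} gives $K^q$ points of $\Lambda$, namely the starting points of the first rounds. For any two of them there is a time less than $q(p+m)$ at which their orbits lie over different members of the collection formed by $J$ and the windows. These arcs are a positive distance $\epsilon_0$ apart. So the $K^q$ points are $(q(p+m),\epsilon_0)$-separated, which gives the entropy bound.

Let $\Lambda_i$ be the part of $\Lambda$ over $Q_i$. Then $\Lambda_i=T^{i-1}\Lambda_1$, and $p+m$ iterates of $\Lambda_1$ cover $\Lambda$. So the disjoint sets $\Lambda_i$ each have measure at least $1/(p+m)$. If $Q_i\cup Q_{i+1}\subset[-\epsilon,\epsilon]$, then $\Lambda_i\subset W_\epsilon$, since $\theta$ is at most the total curvature between a collision and the next one.
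\end{proof}
It remains to find circuits with large $K$.
\begin{thm}
\label{thm:main}
Let $\U\subset\F$ be open and nonempty. There are integers $r,m\ge1$ such that, for every large $N$, some table in $\U$ carries a circuit with this value of $m$ and with
$$p=4N-2,\qquad\beta=5^{-N},\qquad K\ge2^{N(N-1)/r}.$$
Moreover, for each fixed $\epsilon>0$ the difference $p-p(\epsilon)$ stays bounded as $N\to\infty$.
\end{thm}
\begin{proof}[Proof of Theorem~\ref{thm:measure}, assuming Theorem~\ref{thm:main}]
For $k\ge3$, let $\U_k$ be the set of tables in $\F$ that carry some circuit with
$$\beta<\frac1k,\qquad\frac{\log K}{p+m}>\omega(\beta),\qquad\frac{p(1/k)}{p+m}>1-\frac1k.$$
It is open by Lemma~\ref{lem:open}. The circuits of Theorem~\ref{thm:main} satisfy all three conditions for large $N$, because then $\log K/(p+m)\ge N/(6r)$ while $\omega(5^{-N})=o(N)$. So $\U_k$ is dense. The set $\mathcal V_k$ of tables in $\F$ with $\kappa>0$ on $[1/k,1-1/k]$ is open, and it is dense by Lemma~\ref{lem:segment}.

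Let $\gamma\in\bigcap_k(\U_k\cap\mathcal V_k)$. Its curvature is positive away from $\gamma(0)$, so it is strictly convex. Corollary~\ref{cor:entropy} and Theorem~\ref{thm:var} give $\beta_k<1/k$ and an ergodic measure $\mu_k$ on $X_{\beta_k}$ with $h_{\mu_k}(T)>\omega(\beta_k)$ and $\mu_k(W_{1/k})>1-1/k$. The sets $W_{1/k}$ shrink to the point $(\gamma(0),0)$, which proves the convergence.
\end{proof}

\section{Construction}
\label{sec:construction}
We now prove Theorem~\ref{thm:main}. By Lemma~\ref{lem:segment}, $\U$ contains a table $\gamma_0$ whose curvature vanishes exactly on a segment around $\gamma_0(0)$. Choose coordinates and the unit of length so that $\gamma_0(0)$ is the origin, the segment lies on the $x$-axis and contains $[-3,3]$, and the table lies above it. A change of unit only rescales $L$ and $\nu$ by the same factor.

Near the segment, $\gamma_0$ is the graph of a function $f$, with $f''>0$ off the segment. Fix a smooth cutoff $\xi$ that equals $1$ near the segment and has compact support in the domain of $f$. For a smooth function $h$ on $\R$, let $\gamma[h]$ be the curve obtained by moving each point $(x,f(x))$ to $(x,f(x)+\xi(x)h(x))$. There are $r\ge2$ and $\eta>0$ such that
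\begin{equation}
\label{eqn:nbhd}
\gamma[h]\in\U\quad\text{if $h$ is convex, vanishes near $0$, and }\|h\|_{C^r(\operatorname{supp}\xi)}\le\eta.
\end{equation}
Indeed, $f+\xi h$ is convex near the segment, where $\xi=1$, and on the rest of $\operatorname{supp}\xi$ the function $f''$ has a positive lower bound. So $\gamma[h]\in\F$ for small $\eta$. Also, $\U$ contains every table of $\F$ that is close enough to $\gamma_0$ in some $C^r$ norm.

On the graph, the abscissa $x$ is an increasing function of the parameter that does not depend on $h$. We use it to name points and windows. We take for $a$ and $b$ the points $x=-2$ and $x=2$.

\subsection{The polygon}
For $n\ge1$ put
$$x_n=\frac1n,\qquad l_n=x_n-x_{n+1},\qquad\sigma_n=4^{-n},\qquad M_n=\lceil2^{n/r}\rceil.$$
Note that $M_n\le M_{n+1}\le2M_n$ and $M_n\le2^n$.

Fix $N\ge2$. We define an even, continuous, piecewise linear function $g_0$. It vanishes on $[0,x_N]$ and has slope $1$ on $[1,\infty)$. For $n=N-1,\dots,1$ in turn, write the points of $[x_{n+1},x_n]$ as $x=x_{n+1}+l_n(1+t)/2$ with $|t|\le1$, and consider the half-ellipse
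$$E_n(x)=g_0(x_{n+1})+\sigma_n(x-x_{n+1})-\frac{\sigma_nl_n}{32}\sqrt{1-t^2}.$$
On this interval $g_0$ is the linear interpolant of $E_n$ at the nodes
$$t=-1,\qquad t=\frac{j}{2M_n}\quad(1\le j\le M_n),\qquad t=1.$$
A chord or tangent of slope $\lambda$ of the semicircle $-\sqrt{1-t^2}$ corresponds to one of slope $\sigma_n(1+\lambda/16)$ of $E_n$. The chords between our nodes have $|\lambda|\le\sqrt3$. Hence
\begin{equation}
\label{eqn:slopes}
\text{all chords of $g_0$ over $[x_{n+1},x_n]$ have slopes in }\big[\tfrac78\sigma_n,\tfrac98\sigma_n\big].
\end{equation}
In particular $g_0$ is convex.

Call $\pm x_1,\dots,\pm x_N$ the \emph{main} corners of $g_0$, and call the other corners \emph{inner}. A corner $c$ has \emph{level} $n$ if $x_{n+1}<|c|\le x_n$. We arrange the corners into \emph{groups}. Each main corner is a group by itself, and the inner corners between two consecutive main corners form a group. There are no corners between $-x_N$ and $x_N$. So there are $p=4N-2$ groups, which we number from left to right.

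For a corner $c$, let $\lambda_-<\lambda_+$ be the one-sided slopes of $g_0$ at $c$. Let $\lin$ be the slope of a chord arriving at $c$ from any corner of the preceding group, and $\lout$ the slope of a chord from $c$ to any corner of the following group. We set $\lin=-1$ if $c=-x_1$, and $\lout=1$ if $c=x_1$.
\begin{lem}
\label{lem:polygon}
At a corner of level $n$, these four slopes have absolute value at most $\frac92\sigma_n$, and
$$\lambda_-+\frac{\sigma_n}{64M_n}\le\frac{\lin+\lout}2\le\lambda_+-\frac{\sigma_n}{64M_n},\qquad\lout-\lin\ge\frac{\sigma_n}8.$$
At a main corner, both $\sigma_n/(64M_n)$ and $\sigma_n/8$ can be replaced by $\sigma_n/2$.
\end{lem}
\begin{proof}
By symmetry we may take $c>0$. If $c=x_n$, then by \eqref{eqn:slopes} the slopes $\lambda_-,\lin$ lie in $[0,\frac98\sigma_n]$ and the slopes $\lambda_+,\lout$ lie in $[\frac72\sigma_n,\frac92\sigma_n]$. This includes the cases $n=1$ and $n=N$. The mean of $\lin$ and $\lout$ then lies in $[\frac74\sigma_n,\frac{45}{16}\sigma_n]$, and all the claims follow.

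Let $c$ be an inner corner, with coordinate $t$. The bound on the absolute values follows from \eqref{eqn:slopes}. On the semicircle, the incoming and outgoing chords have slopes
$$-\sqrt{\frac{1-t}{1+t}}\qquad\text{and}\qquad\sqrt{\frac{1+t}{1-t}}.$$
Their difference is $2/\sqrt{1-t^2}\ge2$. Their mean is $t/\sqrt{1-t^2}$, which is exactly the slope of the tangent. The second derivative of $-\sqrt{1-t^2}$ is at least $1$, and the adjacent nodes are at distance at least $1/(2M_n)$. So the slopes of the two adjacent edges differ from that of the tangent by at least $1/(4M_n)$. It remains to multiply by $\sigma_n/16$.
\end{proof}

\subsection{Rounding the corners}
The window of a corner $c$ of level $n$ is
$$P(c)=[c-\rho_n,c+\rho_n],\qquad\rho_n=10^{-7}\,l_n/M_n.$$
The sequence $\rho_n$ decreases, and the corners in $[x_{n+1},x_n]$ are at least $l_n/(4M_n)$ apart. So the windows are pairwise disjoint. They also avoid $0$.

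Fix a smooth convex function $H$ with $H(x)=\max\{x,0\}$ for $|x|\ge1$ and $H(x)-H(-x)=x$. Let $g=g_0$ outside the windows, and on $P(c)$ let
$$g(x)=g_0(c)+\lambda_-(x-c)+(\lambda_+-\lambda_-)\,\rho_nH\Big(\frac{x-c}{\rho_n}\Big).$$
Then $g$ is smooth, even and convex, and it vanishes near $0$. Its slopes at the left and right endpoints of $P(c)$ are $\lambda_-$ and $\lambda_+$.
\begin{lem}
\label{lem:smooth}
\leavevmode
\begin{enumerate}
\item The norm $\|g\|_{C^r(\operatorname{supp}\xi)}$ is bounded independently of $N$.
\item Let $c$ have level $n$, let $c'$ belong to an adjacent group, and let $\lambda$ be the slope of the chord of $g_0$ between them. For $u\in P(c')$ and $v\in P(c)$,
$$\Big|\frac{g(v)-g(u)}{v-u}-\lambda\Big|\le\frac{\sigma_n}{2000M_n}.$$
\end{enumerate}
\end{lem}
\begin{proof}
We have $g(0)=0$ and $|g'|\le1$. For $2\le j\le r$, the derivative $g^{(j)}$ vanishes outside the windows. On a window of level $n$ it is
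$$O_r(\sigma_n\rho_n^{-r})=O_r(4^{-n}n^{2r}2^n),$$
which is bounded in $n$. This proves (i).

For (ii), let $k\in\{n-1,n\}$ be the smaller of the two levels. Both windows have radius at most $\rho_k$, and $|c-c'|\ge l_k/4$. Hence $|v-u|\ge l_k/5$. On each of the two windows, $g$ and $g_0$ are $5\sigma_k$-Lipschitz and agree at the endpoints. So $|g(v)-g_0(c)|$ and $|g(u)-g_0(c')|$ are at most $10\sigma_k\rho_k$. As $|\lambda|\le5\sigma_k$, we obtain
$$|g(v)-g(u)-\lambda(v-u)|\le30\sigma_k\rho_k.$$
The error in the slope is therefore at most $150\cdot10^{-7}\sigma_k/M_k$. Finally, $\sigma_k/M_k\le8\sigma_n/M_n$.
\end{proof}

\subsection{The circuit}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eqn:nbhd} and Lemma~\ref{lem:smooth}(i), we can fix $0<\delta\le10^{-3}$, independent of $N$, such that $\gamma=\gamma[\delta g]$ lies in $\U$ for every $N$. The perimeters of these tables are bounded by some $L_0$. Put
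$$\nu=10^{-6}\delta^2,\qquad m=\lfloor L_0/\nu\rfloor+1,\qquad\beta=5^{-N},$$
and let $\PP_i$ consist of the windows of the corners in the $i$th group. Then $p=4N-2$ and
$$K=\prod_{n=1}^{N-1}M_n^2\ge2^{N(N-1)/r}.$$
Each level has at most four groups, and the windows of level $n$ lie in $|x|\le2/n$. So $p-p(\epsilon)$ is bounded for fixed $\epsilon$. Condition (C3) holds for large $N$. It remains to check (C2) and (C1). By the \emph{direction} of a vector we mean its signed angle with the positive $x$-axis.

We begin with the point $a$. Over $[-3,-1-\rho_1]$ the table is a segment of slope $-\delta$. Over $Q_1=P(-1)$ it rises at most $2\rho_1\delta$ above the line containing that segment. Therefore
\begin{equation}
\label{eqn:end}
\tfrac12\le|av|\le2\quad\text{and}\quad\theta^+(a,v)\le3\rho_1\delta\le10^{-6}\delta\qquad\text{for }v\in Q_1.
\end{equation}
Let $u\in J\cup Q_p$ and $v\in Q_1$. If $u=a$, then $G(u,a,v)=0$. Suppose that $u\ne a$ and $\theta^-(u,a)\le\theta^+(a,v)$. Then the angle $\alpha$ between $\gamma(a)-\gamma(u)$ and $\gamma(v)-\gamma(a)$ is at most $2\cdot10^{-6}\delta$. Since $|uv|\ge|ua|+|av|\cos\alpha$, we get
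$$G(u,a,v)\le|av|(1-\cos\alpha)\le\alpha^2<\nu.$$
This proves the first half of (C2).

Next suppose that $G(u,a,v)\le\nu$, and let $\psi$ be the angle between $\gamma(v)-\gamma(u)$ and $\gamma(v)-\gamma(a)$. Projection to the chord from $u$ to $v$ gives $|uv|\le|ua|+|av|\cos\psi$. Hence
$$\nu\ge|av|(1-\cos\psi)\ge\psi^2/\pi^2,$$
so $\psi\le10^{-3}\pi\delta$. Together with \eqref{eqn:end} and $|\arctan\delta-\delta|\le\delta^3$, this shows that
\begin{equation}
\label{eqn:incoming}
\text{the direction of $\gamma(v)-\gamma(u)$ is within $\delta/100$ of $-\delta$.}
\end{equation}
These arguments use only the shape of the table over $[-3,3]$, which is symmetric. So they also give the second half of (C2), and the analogue of \eqref{eqn:incoming} for chords leaving $Q_p$.

We turn to (C1). Let $(u,v,w)$ be admissible, with $v\in P(c)$ and $c$ of level $n$. Let $\alpha_{\mathrm{in}}$, $\alpha_v$ and $\alpha_{\mathrm{out}}$ be the directions of the incoming chord, of the tangent at $v$ and of the outgoing chord. By convexity,
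$$\theta^-(u,v)=\alpha_v-\alpha_{\mathrm{in}},\qquad\theta^+(v,w)=\alpha_{\mathrm{out}}-\alpha_v.$$
A slope $\lambda$ of $g$ corresponds to the direction $\arctan(\delta\lambda)$. For $|\lambda|\le5\sigma_n$ we have
$$\big|\delta^{-1}\arctan(\delta\lambda)-\lambda\big|\le\frac{\delta^2|\lambda|^3}{3}\le\frac{\sigma_n}{2000M_n}.$$

Assume first that $c\ne\pm x_1$, and put $e=\sigma_n/(1000M_n)$. By Lemma~\ref{lem:smooth}(ii), the numbers $\alpha_{\mathrm{in}}/\delta$ and $\alpha_{\mathrm{out}}/\delta$ are within $e$ of the corresponding slopes $\lin$ and $\lout$. At the left endpoint of $P(c)$, the number $\alpha_v/\delta$ is within $e$ of $\lambda_-$. So Lemma~\ref{lem:polygon} gives there
$$\frac{\theta^+-\theta^-}{\delta}\ge\lin+\lout-2\lambda_--4e\ge\frac{\sigma_n}{32M_n}-4e>0.$$
In the same way $\theta^+-\theta^-<0$ at the right endpoint. For every $v\in P(c)$,
$$\frac{\theta^++\theta^-}{\delta}\ge\lout-\lin-2e\ge\frac{\sigma_n}9.$$

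If $c=\pm x_1$, then by \eqref{eqn:incoming} and its analogue the same approximations hold with $e=1/100=\sigma_1/25$. The three conclusions persist, because at a main corner Lemma~\ref{lem:polygon} provides the margin $\sigma_1/2$.

In all cases $\theta^++\theta^-\ge\delta4^{-N}/9$, which exceeds $2\beta=2\cdot5^{-N}$ for large $N$. This proves (C1), and with it the theorem.
\end{proof}

\end{document}
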